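# Monodromy of higher Weierstrass points in arbitrary families of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** By following Weierstrass points to well-chosen stable curves, Eisenbud and Harris [8] proved that their monodromy over the whole moduli space is the symmetric group. *What is the monodromy in a given family, whose singular members, if it has any, cannot be chosen?* We treat this question for Weierstrass points of large order, in every non-isotrivial one-parameter family of complex curves. Apart from a fixed finite set, the points of each large order on the generic fiber are simple and form a single orbit. Modulo automorphisms, their monodromy group is alternating or symmetric. The same holds over any finitely generated field for a curve with transcendental moduli.

## 1. Higher Weierstrass points

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over a field of characteristic zero. Let $\omega$ be its canonical sheaf and $L$ an invertible sheaf of degree $d>0$. For $nd>2g-2$ put $N:=nd-g+1$, and let $W_n$ be the ramification divisor of the complete system $|L^n|$. Its points are the *Weierstrass points of order* $n$, and their multiplicities are their *weights*. We have $\deg W_n=gN^2$, and by Riemann–Roch no weight exceeds $g^2$. Let $\Gamma_n$ be the group of geometric automorphisms $\sigma$ of $X$ with $\sigma^*L^n\cong L^n$.

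**Theorem 1.** *Let $K$ be the function field of a smooth, projective complex curve $B$. Assume that $X$ and $L$ are defined over $K$ and that $X$ is not isotrivial. Then there are an integer $n_0$ and a finite set $S\subset X(\bar K)$, stable under $\mathrm{Gal}(\bar K/K)$ and $\mathrm{Aut}(X_{\bar K})$, such that the following hold for $n\ge n_0$ and $R_n:=\mathrm{Supp}(W_n)\smallsetminus S$.*

(a) *The points of $R_n$ have weight $1$ and form a single Galois orbit.*

(b) *The Galois group acts on $R_n/\Gamma_n$ as the alternating or the symmetric group.*

Thus $|R_n|=gN^2-O(1)$. The set $S$ is needed, since the branch points of a hyperelliptic curve are Weierstrass points of every power of $\omega$. So is $\Gamma_n$, since the Galois group permutes its orbits. Our $n_0$ is not effective, and we do not decide between the two groups in (b).

The method of [8] needs degenerations in which the limits of Weierstrass points are understood, as they are for two components meeting at general points [9]. A given family need not contain any, so we take limits in $n$ instead. We first show that every orbit has at least $cn^2$ points, and then that the limit of $W_n/n^2$ cannot be split in two.

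Theorem 1 for a finite extension of $K$ implies it for $K$, after enlarging $S$. So assume that $X$ has a rational point $o$, and use it to identify $\mathrm{Pic}^{g-1}X$ with the Jacobian $J$. The theta divisor $\Theta\subset J$ is irreducible, ample and normal, and has trivial stabilizer. By Torelli's theorem, the automorphisms of the variety $J$ preserving $\Theta$ are the maps
$$M\mapsto\sigma_*M\quad\text{and}\quad M\mapsto\omega\otimes\sigma_*M^{-1},\qquad\sigma\in\mathrm{Aut}(X).\tag{1}$$

Put $\xi(p):=L(-dp)$ and $\iota(p):=(g-1)(p-o)$, and let
$$\varphi_n:=n\xi+\iota\colon X\to J,\qquad\text{so that}\quad\varphi_n(p)=L^n(-Np).$$
The Wronskian is the determinant of evaluation on $Np$. Hence $W_n=\varphi_n^*\Theta$, also in families.

Let $Z_p\subset\Theta$ be the set of $M$ such that $M(-p)$ or $\omega\otimes M^{-1}(-p)$ is effective. It has dimension $g-2$. If $p$ has weight at least $2$, then $h^0(L^n(-(N+1)p))\ge1$ or $h^0(L^n(-(N-1)p))\ge2$. In either case $\varphi_n(p)\in Z_p$.

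**Lemma 2.** *Over an algebraically closed field:*

(a) *If $\Theta$ contains a translate of an abelian subvariety $A'$, then $\dim A'\le(g-1)/2$.*

(b) *Let $Y$ be a translate of an abelian subvariety $A'\subseteq J\times J$ that surjects onto both factors. Then $Y\cap(\Theta\times\Theta)$ has codimension at least $2$ in $Y$, unless $Y$ is the graph of one of the maps* (1).

*Proof.* (a) Near a general point $M$ of the translate, $h^0$ is constant along it. So for nonzero $s\in H^0(M)$ and $s'\in H^0(\omega\otimes M^{-1})$, the form $ss'$ annihilates $\mathrm{Lie}\,A'$. The divisor of $ss'$ determines $M$ up to finitely many choices. Hence $\dim A'\le g-\dim A'-1$.

(b) Suppose the divisors $\mathrm{pr}_1^{-1}\Theta$ and $\mathrm{pr}_2^{-1}\Theta$ of $Y$ share a component $E$. Both projections map $E$ onto $\Theta$, so the stabilizer of $E$ in $A'$ is trivial. That stabilizer contains the identity component of each $\ker(\mathrm{pr}_j|_{A'})$, so these kernels are finite. Then $\mathrm{pr}_j^{-1}\Theta$ is normal and ample, hence irreducible, and equals $E$. So both kernels stabilize $E$, and are trivial. Thus $Y$ is the graph of an automorphism preserving $\Theta$. ∎

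Statement (a) is known; see [1] and [6].

## 2. Heights and derivations

In this section $K$ is the function field of a smooth, projective curve $B$ over any algebraically closed field $\kappa$ of characteristic zero. Fix a nonzero derivation $\partial$ of $K/\kappa$ and extend it to $\bar K$. For a finite extension $K'=\kappa(B')$ and $z\in\mathbb P^r(K')$, put
$$h(z):=\frac{\deg z^*\mathcal O(1)}{[K':K]},\qquad\rho(K'):=\frac{\deg\mathrm{Ram}(B'/B)}{[K':K]}.$$
For $z\in\mathbb A^r$ write $h(z):=h(1:z)$. Note that $\rho$ does not decrease in towers.

**Lemma 3.** (a) *Let $z\in\mathbb A^r(\bar K)$. If the monomials in $z$ of degree at most $m$ span $K'(z)$ over $K'$, then $\rho(K'(z))\le\rho(K')+2m\,h(z)$. One can always take $m=[K'(z):K']-1$.*

(b) *For $a\in K'$ we have $h(\partial a)\le2h(a)+\rho(K')+c$, where $c$ depends only on $\partial$.*

*Proof.* Let $p\colon B''\to B'$ correspond to $K'(z)/K'$, and let $\mathcal N:=z^*\mathcal O(m)$. The bundle $p_*\mathcal N$ is generically generated by global sections. So its degree, which is $\deg\mathcal N-\frac12\deg\mathrm{Ram}(p)$, is nonnegative. This is the inequality in (a). The last assertion of (a) holds because the spans grow strictly with $m$ until they fill $K'(z)$.

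For (b), the poles of $da$ are bounded by twice those of $a$. The poles of $\partial$ on $B'$ are bounded by the ramification divisor plus the pullback of its poles on $B$. ∎

We shall study sequences of points by means of a nonprincipal ultrafilter on $\mathbb N$. Statements about the index $i$, including $O(\cdot)$, refer to a set in the ultrafilter. Let $\mathbb F$ be the ultrapower of $\bar K$. It is an algebraically closed differential field, and its field of constants is the ultrapower $\kappa^*$.

Fix finite extensions $K_i/K$, real numbers $H_i\ge1+\rho(K_i)$, and integers $n_i$. Let
$$k_0:=\{(a_i)\in\mathbb F\mid a_i\in K_i,\ h(a_i)=O(H_i)\},$$
and let $k$ be the algebraic closure of $k_0$ in $\mathbb F$. By Lemma 3(b), both are differential fields. They contain $K$ and $\kappa^*$, and all elements of $k$ have height $O(H_i)$.

Let $A$ be a projectively embedded abelian variety defined either over $K$ or over $\kappa^*$. In the second case $A$ is given by a sequence of abelian varieties over $\kappa$. Let $u,w\in A(k_0)$, and put
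$$y=(y_i):=(n_iu_i+w_i)\in A(\mathbb F).$$

**Proposition 4.** *The smallest closed $k$-subvariety of $A$ containing $y$ is a translate $y+A'$ of an abelian subvariety. Here $A'$ is defined over $\bar K$, respectively over $\kappa^*$, and the image of $y$ in $A/A'$ has height $O(H_i)$.*

*Proof.* Let $G$ be the universal vector extension of $A$ in the first case, and $G:=A$ in the second. Then $\partial$ extends to a derivation $\delta$ of $\mathcal O_G$ compatible with the group law. For the first case see [2]; in the second, let $\partial$ act on coefficients. Extend $\delta$ to $G_{\mathbb F}$.

By compatibility, $\delta$ preserves the ideal $\mathfrak m$ of the origin. Moreover, each $z\in G(\mathbb F)$ has a logarithmic derivative: an invariant vector field $\ell(z)$ such that the translation $t_z$ satisfies
$$\delta\circ t_z^*=t_z^*\circ(\delta+\ell(z)).\tag{2}$$
It follows that $\ell$ is additive, and that for $f$ regular at $z$,
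$$\partial(f(z))=((\delta+\ell(z))f)(z).\tag{3}$$
The map $\ell$ is computed termwise on sequences, and sends $G(k)$ into $\mathrm{Lie}\,G(k)$.

Lift $u,w$ to $\tilde u,\tilde w\in G(k)$, and put $\tilde y:=(n_i\tilde u_i+\tilde w_i)$. The sequence $\nu:=(n_i)$ is a constant, so $\nu\in k$. Therefore
$$\ell(\tilde y)=\nu\,\ell(\tilde u)+\ell(\tilde w)\in\mathrm{Lie}\,G(k).$$
Let $\tilde Y$ be the smallest closed $k$-subvariety containing $\tilde y$. By (3), its ideal is stable under $\delta+\ell(\tilde y)$. By (2), the ideal of the irreducible variety $V:=\tilde Y_{\mathbb F}-\tilde y$ is stable under $\delta$. So for each $r$, this ideal gives a $\delta$-stable subspace of $(\mathcal O_{G,0}/\mathfrak m^r)\otimes\mathbb F$.

We claim that these subspaces are defined over $k$. In the second case the differential module is trivial, so they are defined over $\kappa^*$. In the first case, passing to an exterior power, we have a sequence of stable lines in a fixed differential module $M$ over $\bar K$. By Jordan–Hölder, the stable lines of $M$ fall into finitely many isomorphism classes $\Lambda$. Each $\mathrm{Hom}(\Lambda,M)$ is finite-dimensional over $\kappa$. So every stable line is spanned by a $\kappa$-linear combination of a fixed finite set of vectors. As $k$ contains $\bar K$ and $\kappa^*$, the claim follows.

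Since $V$ is irreducible and contains $0$, it is determined by these subspaces. Hence $V$ is fixed by $\mathrm{Aut}(\mathbb F/k)$, and is defined over $k$. The closed set $\{z\mid V+z=\tilde Y\}$ is then defined over $k$. It contains $\tilde y$, hence all of $\tilde Y$. So $V$ is its own stabilizer, and is a subgroup.

Let $A'$ be the image of $V$ in $A$. Its field of definition is given by the rigidity of abelian subvarieties. Finally, the image of $y$ in $A/A'$ is $k$-rational. ∎

The use of jets in this proof is due to Pillay and Ziegler [14], following Buium [4].

**Proposition 5.** *Assume that $A$ and a closed subscheme $Z=(Z_i)$ of $A$ are defined over $\kappa^*$. Assume that $Z\cap(y+A')$ is empty or has codimension at least $2$ in $y+A'$. Then, for each $\epsilon>0$, the number of places of $K_i$ at which $y_i$ specializes into $Z_i$ is at most*
$$(\epsilon\,h(y_i)+O(H_i))\,[K_i:K].$$

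*Proof.* The image of $y$ in $A/A'$ is $k_0$-rational, so $Y:=y+A'$ is defined over $k_0$. So is the derivation $D:=\delta+\ell(y)$ of $\mathcal O_Y$. Put $Z':=Z\cap Y$ and
$$I_r:=\{f\in\mathcal O_Y\mid D^jf\in I_{Z'}\text{ for }0\le j<r\}.$$
By the Leibniz rule $I_r$ is an ideal, and $D^r$ induces an $\mathcal O_Y$-linear injection $I_r/I_{r+1}\to\mathcal O_{Z'}$. So $H^0(I_r(m))$ has codimension $O(rm^{\dim Y-2})$ in $H^0(\mathcal O_Y(m))$.

Take $r:=\lceil m/\epsilon\rceil$ with $m$ large. We obtain a form $s$ of degree $m$ over $k_0$ that gives a nonzero section of $I_r(m)$. By Proposition 4, $s(y)\ne0$.

On each standard chart $x_a\neq0$ and for each $j<r$, write $D^j(s/x_a^m)$ on $Y$ as a polynomial combination of the equations of $Z$. These expressions and $s$ involve finitely many coefficients in $k_0$. Discard the places of $K_i$ where one of the coefficients has a pole, or where $\partial$ has a zero or a pole. There are $O(H_i)[K_i:K]$ such places.

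Suppose $y_i$ meets $Z_i$ at a remaining place, and choose a chart in which $y_i$ is integral there. By (3), the function $(s/x_a^m)(y_i)$ and its first $r-1$ derivatives vanish at that place. So it vanishes to order at least $r$. But $s(y_i)$, as a rational section of $y_i^*\mathcal O(m)$, has at most $(m\,h(y_i)+O(H_i))[K_i:K]$ zeros. ∎

The idea behind Proposition 5 is Yamanoi's [17]. See [10] for recent inequalities of this kind over function fields.

## 3. Degrees and coincidences

Let $K$, $X$ and $L$ be as in Theorem 1. On $X(\bar K)$, let $h$ be the height for a projective embedding, increased by $1$. Let $\hat h$ denote Néron–Tate heights.

**Theorem 6.** *There are a finite set $S$ and a constant $c>0$ such that, for every $n$ and every point $P$ of $W_n$ outside $S$,*
$$\rho(K(P))\ge c\,n^2h(P)\quad\text{and}\quad[K(P):K]\ge c\,n^2.$$

*Proof.* By Lemma 3(a) it is enough to prove the first inequality. Suppose it fails. Then there are distinct points $P_i\in W_{n_i}$ with $\rho(K(P_i))=o(n_i^2h(P_i))$. Each $W_n$ is finite, so $n_i\to\infty$.

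Apply Proposition 4 with $A:=J$, $K_i:=K(P_i)$, $y_i:=\varphi_{n_i}(P_i)$ and $H_i:=\rho(K_i)+h(P_i)$. Since $y\in\Theta$, we have $y+A'\subseteq\Theta$. Let $q\colon J\to J/A'$ be the quotient map. By Lemma 2(a),
$$\dim J/A'\ge(g+1)/2>1.\tag{4}$$
Also,
$$n_i^2\,\hat h(q\xi P_i)\le2\hat h(qy_i)+2\hat h(q\iota P_i)=O(H_i).$$
So $\hat h(q\xi P_i)=o(h(P_i))$. Since $q\xi$ is finite, $h=O(\hat h\circ q\xi+1)$ on $X$. Hence $h(P_i)$ is bounded and $\hat h(q\xi P_i)\to0$.

The geometric Bogomolov theorem ([5], Thm. A) says that an irreducible curve in an abelian variety over $\bar K$ with a dense sequence of small points is a translate of an elliptic curve or of a constant curve. The differences of points of $q\xi(X)$ generate $J/A'$, so (4) excludes the first case. Thus the normalization $X'$ of $q\xi(X)$ is constant, and has genus at least $(g+1)/2$. By Riemann–Hurwitz, $X\to X'$ is an isomorphism or an étale double cover. So $X$ is isotrivial, a contradiction. ∎

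Choose a dense affine open set $U\subset B$ over which $X$, $L$ and $o$ extend to a smooth family $\pi\colon\mathcal X\to U$, with fibers $X_t$.

**Proposition 7.** (a) *The number of Weierstrass points of order $n$ and weight at least $2$ on $X_t$ is $o(n^2)$, uniformly for $t\in U$.*

(b) *Let $Y_i\subset(X\times X)_{\bar K}$ be irreducible curves, and $e_i$ the larger of the degrees of the two projections of $Y_i$. Assume that $e_i=o(n_i^2)$, and that $Y_i$ is neither a fiber of a projection nor the graph of an element of $\Gamma_{n_i}$. Then $Y_i$ contains $o(e_in_i^2)$ points of $W_{n_i}\times W_{n_i}$.*

*Proof.* (a) Take $t_i\in U$ and $n_i\to\infty$. View $K_i:=\mathbb C(X_{t_i})$ as an extension of bounded degree of $\mathbb C(\mathbb P^1)$, and take $H_i$ bounded. Let $p$ be the sequence of generic points, $A$ the sequence of squares of the Jacobians, and $y:=(\iota(p),\varphi_{n_i}(p))$.

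The first coordinate of $y$ is $k$-rational, so $A'\subseteq0\times J$. Equality holds, because $\varphi_n$ followed by any nonzero quotient of $J$ has degree at least $N^2$. Now apply Proposition 5 to $Z:=\bigcup_x\{\iota(x)\}\times Z_x$, noting that $h(y_i)=O(n_i^2)$.

(b) Suppose that $Y_i$ contains at least $c\,e_in_i^2$ such points for all $i$, with $c>0$. Then both projections $p_1,p_2$ have degree comparable to $e_i$. Apply Section 2 with constant field $\bar K$, base field $\bar K(X)$, and $K_i:=\bar K(Y_i)$, viewed as an extension through $p_1$.

The points $p_1,p_2\in X(K_i)$ have bounded height. By Lemma 3(a) we may take $H_i=O(e_i)=o(n_i^2)$. Let $A:=J\times J$ and $y_i:=(\varphi_{n_i}p_1,\varphi_{n_i}p_2)$. The image of either coordinate in a nonzero quotient of $J$ has height comparable to $n_i^2$. So $A'$ surjects onto both factors.

The conclusion of Proposition 5 for $Z=\Theta\times\Theta$ would contradict our assumption. By Lemma 2(b), therefore, $\varphi_np_2=\psi\varphi_np_1$ on some $Y_i$, where $n=n_i$ and $\psi$ is one of the maps (1).

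If $\psi$ is of the second kind, the class of $p_2+\sigma p_1$ is constant on $Y_i$. Then $X$ is hyperelliptic, and $\psi$ is also of the first kind. So we may assume $\psi=\sigma_*$. Now the class of $p_2-\sigma p_1$ is constant. Translation by it preserves $X$, hence $\Theta$, so it is zero. Thus $p_2=\sigma p_1$ and $\sigma_*L^n\cong L^n$, contrary to the hypothesis. ∎

## 4. Limit Weierstrass currents

Let $\mathcal W_n:=\varphi_n^*\Theta\subset\mathcal X$. On a small coordinate ball $\Omega\subset\mathcal X$, choose a period matrix $\tau$ and a holomorphic lift $w\colon\Omega\to\mathbb C^g$ of $\xi$. Then $\mathcal W_n$ is the zero divisor of
$$F_n:=\theta(nw+w_0,\tau),$$
where $\theta$ is Riemann's theta function and $w_0$ is holomorphic and independent of $n$. Write $w=b_1+\tau b_2$, with $b=(b_1,b_2)\colon\Omega\to\mathbb R^{2g}$.

There is a positive quadratic form $Q(w,\tau)$ in $\mathrm{Im}\,w$ such that $|\theta|e^{-Q}$ is periodic. Put $\beta:=dd^cQ(w,\tau)$, where $dd^c\log|f|=[\mathrm{div}f]$. This is the pullback under $\xi$ of the Betti form; see [5], §2. It is a closed, real-analytic, semipositive $(1,1)$-form on all of $\mathcal X$. It is positive on the fibers, and its kernel is that of $db$.

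If $T$ and $T'$ are positive $(1,1)$-currents with $T+T'=\beta$, they have locally bounded measurable coefficients. So $T\wedge T'$ is defined almost everywhere.

**Lemma 8.** *Let $T$ and $T'$ be closed, positive $(1,1)$-currents on $\mathcal X$ with $T+T'=\beta$ and $T\wedge T'=0$. Then $T=0$ or $T'=0$.*

*Proof.* Call a tangent vector *horizontal* if it is $\beta$-orthogonal to the fiber. This defines a parallel transport between the fibers of $\pi$. Let $\mathcal D$ be the real-analytic set where $\beta\wedge\beta=0$. On $\mathcal D$, the horizontal vectors are killed by $db$.

First we show that $\mathcal D\ne\mathcal X$. Otherwise transport preserves $b$. It then preserves the space of real harmonic $1$-forms on the fibers, which is spanned by the components of $db$. At a general point of a fiber, with local coordinate $x$, the harmonic forms vanishing there are differentials of functions whose Hessians fill the plane $\{\mathrm{Re}(ax^2)\mid a\in\mathbb C\}$. This plane determines the conformal structure. So transport is conformal, and $X$ is isotrivial, a contradiction.

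Off $\mathcal D$, let $s_1,s_2\in[0,1]$ be the eigenvalues of $T$ relative to $\beta$. The hypothesis gives $s_1(1-s_2)+s_2(1-s_1)=0$ almost everywhere. Hence $T=1_E\beta$ for a measurable set $E$.

Since $T$ is closed, $d1_E\wedge\beta=0$. Split $\beta$ into its vertical and horizontal parts. The first vanishes nowhere, and the second vanishes exactly on $\mathcal D$. So, as distributions, the horizontal derivatives of $1_E$ vanish everywhere and the vertical ones vanish off $\mathcal D$. Thus $1_E$ is invariant under transport, and so is the support $\Sigma\subseteq\mathcal D$ of $d1_E$.

Suppose that $T$ and $T'$ are both nonzero. Then the locally constant function $1_E$ on $\mathcal X\smallsetminus\Sigma$ takes both values on each fiber. Choose $t$ with $X_t\not\subseteq\mathcal D$. The set $\mathcal D\cap X_t$ is a finite graph with analytic edges of finite length. The set $\Sigma_t:=\Sigma\cap X_t$ lies in this graph and separates the two values, so it contains an arc.

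Since $b$ is constant along the transport of points of $\Sigma$, the set $\xi(\Sigma_t)$ is invariant under the monodromy action on the torus $J_t$. Therefore
$$\chi\mapsto\int_{\xi(\Sigma_t)}|\chi|$$
is a monodromy-invariant seminorm on the translation-invariant real $1$-forms of $J_t$. The annihilator of its kernel is a subrepresentation of $H_1(J_t,\mathbb R)$ with bounded monodromy. It contains the tangent vectors to the image of our arc.

The sum of all subrepresentations with bounded monodromy is a sum of isotypic components. So it is a sub-Hodge structure by ([7], Prop. 1.13), that is, a complex subspace of $\mathrm{Lie}\,J_t$. No nonzero holomorphic form vanishes along an arc, so this subspace is everything. The monodromy is then bounded and integral, hence finite. So the period map is constant and $X$ is isotrivial, a contradiction. ∎

**Theorem 9.** *Suppose that $\mathcal W_n=C_n+C_n'$ for infinitely many $n$, where $C_n$ and $C_n'$ are effective divisors. Then the smaller of their degrees over $U$ is $o(n^2)$.*

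*Proof.* We first show that $n^{-2}[\mathcal W_n]\to\beta$. For each nonzero integer vector $\chi$, the analytic function $\chi\cdot b$ is nonconstant. By Weyl's criterion and the Riemann–Lebesgue lemma,
$$(z,nb(z))\ \text{ equidistributes in }\ \Omega\times\mathbb R^{2g}/\mathbb Z^{2g}.\tag{5}$$
The function $|\theta|e^{-Q}$ is bounded, and is nonzero almost everywhere. So the plurisubharmonic functions $n^{-2}\log|F_n|$ are uniformly bounded above and converge in measure to $Q(w,\tau)$. Hence they converge in $L^1_{\rm loc}$, which proves the assertion.

Any subsequence now has a further subsequence on which $n^{-2}[C_n]\to T$ and $n^{-2}[C_n']\to T'$, with $T+T'=\beta$. By Lemma 8 it is enough to prove that $T\wedge T'=0$ on each ball $\Omega'\Subset\Omega$.

We look at $\mathcal W_n$ at scale $1/n$. For $\zeta\in\mathbb C^2$, $z\in\bar\Omega$ and $e=(e_1,e_2)\in[0,1]^{2g}$, put
$$f(\zeta;z,e,\epsilon):=\theta\Big(\frac{w-b_1(z)-\tau b_2(z)}{\epsilon}+w_0+e_1+\tau e_2,\ \tau\Big),$$
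where $w$, $w_0$ and $\tau$ are evaluated at $z+\epsilon\zeta$. The numerator vanishes at $\epsilon=0$, so $f$ is real-analytic in all variables, including at $\epsilon=0$. If $\epsilon=1/n$ and $e\equiv nb(z)$, then $f$ defines $\mathcal W_n$ in the coordinate $\zeta$.

In a compact subanalytic family, the number of connected components of the fibers is bounded ([3], Thm. 3.14). Apply this to the intersections of $\{f=0\}$ with lines and with its own small translates. Since the multiplicities of $\mathcal W_n$ are at most $g^2$, we obtain a constant $c_0$ such that, in every ball of radius $1/n$:

(i) the area of $\mathcal W_n$ is at most $c_0n^{-2}$;

(ii) for almost all vectors $a,a'$ of length at most $1/n$, the divisors $\mathcal W_n+a$ and $\mathcal W_n+a'$ have intersection number at most $c_0$.

For (ii) we use that almost all pairs of translates of a reduced curve are transversal.

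At $\epsilon=0$, the function $f$ is the restriction of $\theta$ along an affine map $\mathbb C^2\to\mathbb C^g$, and varying $e$ translates this map arbitrarily. Let $\mathcal B$ be the compact set of pairs $(z,e)$ for which $f(\cdot\,;z,e,0)$ and its differential have a common zero with $|\zeta|\le2$. By Sard's theorem, and because $\dim\mathrm{Sing}\,\Theta\le g-3$, the set $\mathcal B$ has measure zero.

Fix $\eta>0$, and choose an open neighborhood of $\mathcal B$ whose closure has measure less than $\eta$. Call $z$ *bad* for $n$ if $(z,nb(z))$ lies in this neighborhood. By (5), the bad points have volume less than $\eta$ for large $n$.

Near the other points, the rescaled divisor is uniformly smooth and reduced, by compactness and the implicit function theorem. So there is $r\in(0,1/4)$ with the following property. If $n$ is large and $z$ is not bad, then inside the ball of radius $1/n$ about $z$, the curves $C_n$ and $C_n'$ stay more than $2r/n$ apart.

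Convolve $n^{-2}[C_n]$ and $n^{-2}[C_n']$ with a mollifier of radius $r/n$. We get closed forms $\alpha_n$ and $\alpha_n'$ converging weakly to $T$ and $T'$. By (i), they are bounded independently of $n$. The wedge product is weakly continuous on bounded sequences of closed forms; this is the div–curl lemma [15]. Thus $\alpha_n\wedge\alpha_n'\to T\wedge T'$.

Now $n^4\int_{\Omega'}\alpha_n\wedge\alpha_n'$ is an average of the intersection numbers of $C_n+a$ and $C_n'+a'$ in $\Omega'$, with $|a|,|a'|\le r/n$. Every $z$ within $1/(2n)$ of one of these intersection points is bad. By (ii), almost all these intersection numbers are at most $c_1n^4\eta$, where $c_1$ does not depend on $\eta$. So $\int_{\Omega'}T\wedge T'\le c_1\eta$. Let $\eta\to0$. ∎

*Proof of Theorem* 1(a). Take $S$ as in Theorem 6, enlarged so as to be stable. Suppose the part of $W_n$ outside $S$ is not a prime divisor over $K$. Then it is the sum of two nonzero effective $K$-divisors. Each has degree at least $cn^2$ by Theorem 6. By Theorem 9, this happens for only finitely many $n$. ∎

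The same argument, with the same $S$, applies over any fixed finite extension of $K$.

## 5. Galois groups

Enlarge $K$ so that all automorphisms of $X$ are defined over $K$, and so that $X$ has a regular semistable model $\pi\colon\bar{\mathcal X}\to B$. Enlarge $S$ to contain the fixed points of the nontrivial automorphisms, and the complement of an affine chart of $X$. Throughout this section $n$ is large.

**Lemma 10.** *The points of $R_n$ have height bounded independently of $n$.*

*Proof.* Extend $L$ to an invertible sheaf $\mathcal L$ on $\bar{\mathcal X}$. The Wronskian is a nonzero section of
$$\mathcal L^{nN}\otimes\omega_\pi^{N(N-1)/2}\otimes\pi^*(\det\pi_*\mathcal L^n)^{-1}.$$
It is regular off the nodes of the fibers, hence everywhere. Since $R^1\pi_*\mathcal L^n$ is torsion, Riemann–Roch gives $\deg\pi_*\mathcal L^n\ge-O(n^2)$. So the zero divisor has degree $O(n^2)$ with respect to a fixed ample divisor. Hence $\sum_{P\in R_n}h(P)=O(n^2)$. By Theorem 1(a), all the terms are equal. ∎

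**Proposition 11.** *There is $c'>0$ such that $[K(P,P'):K(P)]\ge c'n^2$ whenever $P,P'\in R_n$ lie in distinct $\Gamma_n$-orbits.*

*Proof.* Suppose that $l:=[K(P,P'):K(P)]$ is $o(n^2)$ along a sequence. Choose a complex linear combination $f$ of the affine coordinates of $X$ with $K(f(P))=K(P)$. Since $P'$ is conjugate to $P$, the point $z:=(f(P),f(P'))$ generates $K(P,P')$. Its degree is $D:=l|R_n|$, and its height is bounded by Lemma 10.

Let $\Phi\in K[x_1,x_2]$ be a nonzero polynomial of least degree $s$ vanishing at $z$. It is irreducible. Also $s(s+1)/2\le D$, so $s=o(n^2)$.

Put $m:=\lceil D/s\rceil+s$. The polynomials of degree at most $m$, modulo $\Phi$, form a space of dimension $s(2m-s+3)/2>D$. So one of them, prime to $\Phi$, vanishes at $z$. Thus $z$ lies on a zero-dimensional complete intersection in $\mathbb P^2_K$. By the Koszul complex, that scheme imposes independent conditions on forms of degree $s+m-2$. So the monomials in $z$ of at most this degree span $K(z)$.

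By Theorem 6 and Lemma 3(a),
$$cn^2\le\rho(K(P))\le\rho(K(z))=O(D/s+s).$$
Since $s=o(n^2)$, it follows that $s=O(l)$.

The equation $\Phi(f\times f)=0$ therefore defines a curve of degree $O(l)$ in $X\times X$ through all $D$ conjugates of $(P,P')$. So some geometric component $Y$, of degree $e=O(l)$, contains at least a constant times $en^2$ of them. A fiber of a projection contains at most $l$ conjugates, and the graph of an element of $\Gamma_n$ contains none. So $Y$ contradicts Proposition 7(b). ∎

*Proof of Theorem* 1(b). Let $\Delta:=R_n/\Gamma_n$ and $m:=|\Delta|$, so that $m$ is comparable to $n^2$. Let $\mathcal G$ be the image of the Galois group in $\mathrm{Sym}(\Delta)$. It is transitive. By Proposition 11 there is $\epsilon>0$, independent of $n$, such that

$(\ast)$ for each $a\in\Delta$, every orbit of the stabilizer $\mathcal G_a$ on $\Delta\smallsetminus\{a\}$ has at least $\epsilon m$ elements.

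The local monodromy around $t\in U$ moves only points that specialize to points of weight at least $2$ on $X_t$. By Proposition 7(a), it moves $o(m)$ elements of $\Delta$.

At least one of these local monodromies is nontrivial. Indeed, let $K'$ be the field of definition of the $\Gamma_n$-orbit of $P\in R_n$. By Lemmas 3(a) and 10, $\rho(K')\ge\rho(K(P))-O(1)$, which tends to infinity by Theorem 6. Each point of $B\smallsetminus U$ contributes less than $1$ to $\rho(K')$. So $K'$ is ramified over $U$.

Let $\sigma\ne1$ be an element of $\mathcal G$ whose support has least size $s$. We have just seen that $s=o(m)$. Fix $a$ in the support, and let $\sigma'$ be the conjugate of $\sigma$ by a random element of $\mathcal G_a$. Then $\sigma'$ moves $a$. By $(\ast)$, it moves any other given point with probability at most $s/(\epsilon m)$.

By Markov's inequality, we can choose $\sigma'$ so that it fixes $\sigma(a)$ and the two supports share at most $1+2s^2/(\epsilon m)$ points. The commutator of $\sigma$ and $\sigma'$ is nontrivial, because $\sigma$ does not preserve the support of $\sigma'$. A commutator moves at most three times as many points as the two supports share. Hence
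$$s\le3+6s^2/(\epsilon m).$$
As $s=o(m)$, we get $s\le3$.

So $\sigma$ is a transposition or a $3$-cycle. The orbits of the normal subgroup generated by $\sigma$ are blocks for $\mathcal G$, and this subgroup contains the alternating group of each block. By $(\ast)$, each block has more than $\epsilon m$ elements. So there are at most $1/\epsilon$ blocks, and the local monodromies over $U$ preserve each of them.

The blocks thus define an étale cover of $U$ of bounded degree. There are only finitely many such covers, so a single finite extension $K_1/K$ splits them all. Over $K_1$, the set $R_n$ is still a single orbit for large $n$. So there is just one block. ∎

## 6. Other ground fields

**Corollary 12.** *Let $X$ and $L$ be defined over a finitely generated field $F$ of characteristic zero. Assume that $X_{\bar F}$ has no model over $\bar{\mathbb Q}$. Then Theorem 1 holds with $F$ in place of $K$, and the sets $R_n$ are pairwise disjoint for large $n$.*

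*If $X_{\bar F}$ has no nontrivial automorphisms and $n_1$ is large, then the Galois group of $\bigcup_{n\ge n_1}R_n$ contains $\prod_{n\ge n_1}\mathrm{Alt}(R_n)$. Moreover, $\bigoplus_{n\ge n_1}\mathrm{Div}^0(R_n)$ injects into $J(\bar F)$.*

*Proof.* Spread $X$ and $L$ out over a variety with function field $F$. Choose a complex point of it that is generic over $\bar{\mathbb Q}$, and an irreducible complex curve through that point on which the moduli map is nonconstant. The function field $K$ of this curve contains $F$, and Theorem 1 over $K$ implies it over $F$. For large $n$ the orbits $R_n$ have distinct sizes, so they are disjoint.

Now assume there are no nontrivial automorphisms. The closed commutator subgroup of the Galois group lies in $\prod\mathrm{Alt}(R_n)$ and surjects onto each factor. The factors are pairwise non-isomorphic simple groups, so it is the whole product.

The modules $\mathrm{Div}^0(R_n)\otimes\mathbb Q$ are then irreducible and pairwise non-isomorphic. If their sum does not inject into $J(\bar F)\otimes\mathbb Q$, one of them maps to zero. For that $n$, every point of $\xi(R_n)$ has a nonzero multiple in $J(F)$. By the Mordell–Lang theorem for curves, due to Faltings and Raynaud, $\xi(X)$ has only finitely many such points. So $n$ is bounded. ∎

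For the ordinary Weierstrass points of the generic curve, the corresponding independence in the Jacobian was proved in [11].

We do not know whether Theorem 1 holds over number fields. The simplicity and disjointness of the $W_n$ do extend, by the abelian Zilber–Pink theorem of the preprint [13], which is used nowhere else in this paper. It states the following. Let $Y$ be an irreducible subvariety of an abelian variety over $\bar{\mathbb Q}$, and $T$ the smallest torsion coset containing $Y$. Then the points of $Y$ lying on torsion cosets of codimension greater than $\dim Y$ in $T$ are not dense in $Y$.

**Theorem 13.** *Let $X$ and $L$ be defined over $\bar{\mathbb Q}$. Then all but finitely many points of $\bigcup_nW_n$ lie on exactly one $W_n$, and have weight $1$ there.*

*Proof.* Otherwise there are distinct points $p_i$ that either (1) have weight at least $2$ on $W_{n_i}$, or (2) lie on $W_{n_i}$ and $W_{m_i}$ with $n_i<m_i$. In both cases $n_i\to\infty$. Let $G_i$ be the graph of $x\mapsto n_ix$ in $J\times J$, respectively of $x\mapsto(n_ix,m_ix)$ in $J\times J^2$. Let $z_i\in G_i$ be the point over $\xi(p_i)$.

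Passing to a subsequence, assume that every infinite subsequence of the $z_i$ is dense in the same irreducible variety $Y$. The map $\xi$ is birational onto its image. For general $p$, the fiber $Y_p$ of $Y$ over $\xi(p)$ lies in $Z_p-\iota(p)$, respectively in $(\Theta-\iota(p))^2$.

The torsion coset $T$ surjects onto the first factor $J$. Its fibers are finite unions of translates of an abelian subvariety $A'$. Put $r_i:=g-\dim(T\cap G_i)$. The theorem just quoted gives, for large $i$,
$$\dim Y_p\ge\dim A'+r_i-1.\tag{6}$$

Suppose that the image $A_1$ of $A'$ in one of its factors, say that of $n_i$, is not $J$. Let $q\colon J\to J/A_1$ be the quotient. On $T$, the first coordinate $x$ and the coordinate $x'$ in that factor satisfy $l\,q(x')=\alpha(x)$, for some integer $l>0$ and homomorphism $\alpha$. For large $i$ the map $ln_iq-\alpha$ is surjective, so $r_i\ge\dim J/A_1$. By (6), $\dim J/A_1=1$ and $Y_p$ contains a translate of $A'$. Then $\Theta$ contains a translate of $A_1$, against Lemma 2(a).

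So $A'$ surjects onto each factor. In case (1), inequality (6) now contradicts $\dim Z_p=g-2$. In case (2), it forces $r_i=0$ and $\dim Y_p=\dim A'-1$. Hence $T=G_i+A'$. By Lemma 2(b), for general $p$ the translate $(\varphi_{n_i}(p),\varphi_{m_i}(p))+A'$ is the graph of one of the finitely many automorphisms $\psi$ preserving $\Theta$. So $\varphi_{m_i}=\psi\varphi_{n_i}$, and $W_{m_i}=W_{n_i}$. This is impossible, since their degrees differ. ∎

By Corollary 12 and Theorem 13, on every complex curve of genus at least $2$, all but finitely many pluricanonical Weierstrass points are simple and have a single order.

**Acknowledgements.** The limit distribution of $W_n$ on a single curve is due to Mumford and Neeman [12]. Silverman and Voloch [16] studied the points lying on infinitely many $W_n$. Lemma 3(a) is a form of Silverman's bound for discriminants in terms of heights. The use of Betti monodromy in Lemma 8 follows Gao and Habegger, and [5]. The proof of Proposition 11 adapts the genus bounds of Castelnuovo and Halphen, and the commutator argument in Section 5 goes back to Bochert.
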